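\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,fullpage,relsize}
\usepackage[bbgreekl]{mathbbol}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[subsubsection]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Prism}{{\mathlarger{\mathbbl{\Delta}}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Ga}{\mathbf{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\mc}[1]{\mathscr{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
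\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\Ny}{\mathcal{N}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\isomto}{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator*{\colim}{colim}

\title{Filtered prismatization and syntomification over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gurney extended the prismatization of $p$-adic formal schemes to schemes over $\Spec(\Z)$. We do the same for the filtered prismatization and the syntomification. We show that the integral stacks can be recovered from their $p$-adic completions, describe their perfect complexes, and prove that they compute the motivic graded pieces of integral $\THH$, $\TC^-$, $\TP$ and $\TC$ for every quasi-compact, quasi-separated scheme. For local complete intersections we identify the completed filtered prismatization with the even stack of integral $\TC^-$.
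\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $p$ be a prime. Drinfeld \cite{Dr} and Bhatt--Lurie \cite{BL1,BL2,Bh} attach three stacks to a $p$-adic formal scheme $X$:
\[X^{\Prism_p}\to X^{\Ny_p}\to X^{\Syn_p}.\]
The first computes prismatic cohomology, the second adds the Nygaard filtration, and the third adds the Frobenius and computes syntomic cohomology. For $X=\Spf(\Z_p)$ they are denoted $\Sigma_p$, $\Sigma'_p$ and $\Sigma''_p$.

Gurney \cite{Gu} used big Witt vectors to extend the first of the three to a functor $X\mapsto X^{\Prism_\Z}$ on schemes over $\Z$. His main theorems identify its $p$-adic completions with the stacks $X_p^{\Prism_p}$, where $X_p=X\times\Spf(\Z_p)$, and its generic fibre with a filtered de Rham stack $X_\Q^{\dR}$ over $\wh{\A}^1/\Gm$. They give the corresponding statements on cohomology for $X$ syntomic and for $X$ smooth respectively.

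In this article we extend the other two functors. Schemes are allowed to be derived. For $f:X\to\Spec(\Z)$ we write $H_{\Syn_\Z}(X)=Rf^{\Syn_\Z}_*\mc{O}$, and similarly for the other functors.

\begin{theo*}[\ref{theo:fibres}, \ref{coro:basechange}]
For every scheme $X$ there are functorial stacks $X^{\Prism_\Z}\subset X^{\Ny_\Z}\to X^{\Syn_\Z}$, the first of which is Gurney's on discrete rings, with natural isomorphisms
\[X^{\Ny_\Z}\times\Spf(\Z_p)\simeq X_p^{\Ny_p},\qquad X^{\Syn_\Z}\times\Spf(\Z_p)\simeq X_p^{\Syn_p}.\]
All three have generic fibre $X_\Q^{\dR}$. If $X$ is of finite type over $\Z$, with arbitrary singularities, then the inclusions $i_p$ and $i_\Q$ of the $p$-adic and generic fibres satisfy
\[Li_p^*H_{\Syn_\Z}(X)\simeq H_{\Syn_p}(X_p),\qquad Li_\Q^*H_{\Syn_\Z}(X)\simeq\Fil^*\wh{\dR}_{X_\Q},\]
and likewise for $\Ny$ and $\Prism$.
\end{theo*}

Here $\Fil^*\wh{\dR}$ is Hodge-completed derived de Rham cohomology. The stack $X^{\Ny_\Z}$ is defined by a moduli problem in big Witt vectors. It carries a divisor $t:\mc{L}\to\mc{O}$, and we write $\wh{X}^{\Ny_\Z}$ for its completion along $t=0$. It receives a map from the filtered de Rham stack $X^{\dR}$ of $X$ over $\Z$, which is defined using divided powers.

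The theorem above passes from the integral theory to the local ones. The next one goes back. Below, `geometric' means admitting an affine, faithfully flat atlas (\ref{subsubsec:geometric}).

\begin{theo*}[\ref{theo:unique}, \ref{theo:perf}]\
\begin{enumerate}
\item Among functors from affine schemes to geometric stacks over $\wh{\A}^1/\Gm$, each of $X\mapsto X^{\Prism_\Z}$ and $X\mapsto\wh{X}^{\Ny_\Z}$ is determined by its $p$-adic completions and its generic fibre.
\item For every scheme $X$, pullback is an equivalence
\[\Perf(X^{\Syn_\Z})\isomto\Perf(X^{\dR})\times_{\prod_p\Perf(X^{\dR}_p)}\prod_p\Perf(X_p^{\Syn_p}).\]
\end{enumerate}
\end{theo*}

In particular, Gurney's two comparison theorems characterise his functor. Part (ii) produces an integral Breuil--Kisin twist $\mc{O}\{1\}$. To describe its cohomology we use the motivic filtrations of Morin \cite{Mo} and Bhatt--Lurie \cite[\S6.4]{BL1} on integral $\THH$, $\TC^-$ and $\TP$, and that of Bouis \cite{Bo} on integral $\TC$.

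\begin{theo*}[\ref{theo:tc}]
For every quasi-compact, quasi-separated scheme $X$ and every $n\in\Z$,
\[R\Gamma(X^{\Syn_\Z},\mc{O}\{n\})[2n]\simeq\gr^n\TC(X),\qquad R\Gamma(\wh{X}^{\Ny_\Z},\mc{O}\{n\})[2n]\simeq\gr^n\TC^-(X).\]
There are similar formulas for $\THH$ and $\TP$.
\end{theo*}

Finally, $\TC^-$ determines the stack itself.

\begin{theo*}[\ref{theo:even}]
Let $A$ be a discrete ring with bounded $p$-power torsion for every $p$, whose cotangent complex has Tor-amplitude in $[-1,0]$; for example, a syntomic $\Z$-algebra. For $X=\Spec(A)$, the stack $\wh{X}^{\Ny_\Z}$ is the even stack of $\TC^-(A)$.
\end{theo*}

We now indicate what is taken from earlier work. The ring scheme $\wt{W}$ and the notion of a distinguished big Witt vector are Gurney's. Our moduli problem is modelled on the description of $\Sigma'_p$ by Gardner--Madapusi \cite{GM}. The integral motivic filtrations were defined by gluing complexes. Hahn--Raksit--Wilson \cite{HRW} recovered those on $\THH$, $\TC^-$ and $\TP$ from their even filtration, under the hypotheses of the last theorem, and we use their descent method. Gregoric \cite{Gr1} proved the $p$-adic and rational versions of the last theorem. In \cite{Gr2} he suggested defining a filtered prismatization over $\Z$ by spectral methods, and left its computation open. The main new point here is that the Witt vector moduli problem has a universal property (\ref{theo:universal}) which lets one build maps into it one prime at a time.

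As in \cite{Gu}, our generic fibre is Hodge-completed. We make no claim about even stacks outside the hypotheses of the last theorem.

The article is organised as follows. Section \ref{sec:prelim} contains general lemmas and states the $p$-adic results we use. Section \ref{sec:dr} treats the de Rham stack over $\Z$, and Section \ref{sec:witt} proves product decompositions for quotients of $\wt{W}$. In Section \ref{sec:sigma} we construct $\Sigma'_\Z$. In Section \ref{sec:functor} we define the functors and prove the first theorem and the uniqueness statement. Section \ref{sec:cohomology} deals with perfect complexes and $\TC$, and Section \ref{sec:even} with even stacks.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

\subsubsection{Stacks}
Rings are animated and schemes are derived. A stack is an fpqc sheaf of spaces on rings (bounded by a suitable cardinal), and `locally' refers to the fpqc topology. Limits, quotients and completions are derived. Colimits are formed in stacks, so they commute with base change. Flat affine ring schemes over $\Z$, and cones of flat affine quasi-ideals in them, are regarded as sheaves of animated rings.

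For a stack $\mc{X}$ we put $\mc{X}_\Q=\mc{X}\times\Spec(\Q)$ and $\mc{X}_p=\mc{X}\times\Spf(\Z_p)$. Thus $\Spec(R)_p=\colim_k\Spec(R/p^k)$, and $R\Gamma(\mc{X}_p,E)=R\Gamma(\mc{X},E)^\wedge_p$ for $E\in D(\mc{X})$.

\subsubsection{Divisors}\label{subsubsec:divisors}
A divisor on a sheaf of rings $\mc{R}$ is a linear map $\xi:P\to\mc{R}$ with $P$ locally free of rank one. A morphism of divisors is a linear map over $\mc{R}$. The cone $\mc{R}/\xi$ is a sheaf of rings, functorial in $\xi$. If $P=\mc{R}$, then $\underline{\Hom}(\xi,\xi')$ is the sheaf of paths from $\xi$ to $0$ in $\mc{R}/\xi'$.

For divisors $a,b$ on $\Ga$ over $\mc{X}$ we have $\mc{O}/ab=\mc{O}/a\times_{\mc{O}/(a,b)}\mc{O}/b$. Milnor patching \cite[16.2.0.2, 16.2.3.1]{Lu} gives
\begin{equation}\label{eq:patch}
\Perf(\mc{X}_{ab=0})\isomto\Perf(\mc{X}_{a=0})\times_{\Perf(\mc{X}_{a=b=0})}\Perf(\mc{X}_{b=0}).
\end{equation}
It also shows that a bounded above complex on $\mc{X}_{ab=0}$ is perfect if its two restrictions are.

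\subsubsection{The bases $\mc{A}$ and $\mc{B}$}
Let $t:\mc{L}\to\Ga$ be the universal divisor over $\A^1/\Gm$. Let $\mc{A}=\wh{\A}^1/\Gm$ be the substack where $t$ vanishes at all points, and $\mc{B}\supset\mc{A}$ the substack where $t$ vanishes at all points of characteristic zero. Then $\mc{B}_\Q=\mc{A}_\Q$ and $\mc{B}_p=(\A^1/\Gm)_p$. For $\mc{X}$ over $\mc{B}$ we put $\wh{\mc{X}}=\mc{X}\times_{\mc{B}}\mc{A}$.

A divisor over a ring lies in $\mc{B}$ if and only if $k!\,t^k=0$ for some $k$. Since $(k!\,t^k)^2$ divides $(2k)!\,t^{2k}$, the choice of nullhomotopy becomes contractible as $k\to\infty$. Hence
\begin{equation}\label{eq:B}
\mc{B}=\colim_k\,(\A^1/\Gm)_{k!\,t^k=0}.
\end{equation}

\subsection{Geometric and complete morphisms}

\subsubsection{Geometric morphisms}\label{subsubsec:geometric}
We call $\mc{X}\to S$ geometric if, after base change to any affine scheme, there is an affine faithfully flat morphism from an affine scheme to $\mc{X}$. The diagonal is then affine. Geometric morphisms are stable under composition and arbitrary products.

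\begin{lemm}\label{lemm:fibral}
The following can be checked after base change to $\Q$ and to every $\F_p$:
\begin{enumerate}
\item that an affine morphism is flat, faithfully flat, or an isomorphism;
\item that a morphism $\mc{X}\to\mc{Y}$ of geometric $S$-stacks is an isomorphism.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) Only flatness needs an argument. Let $R\to R'$ be flat on these fibres and let $N$ be a discrete $R$-module. Then $N\otimes_RR'$ is discrete if $N$ is a $\Q$-vector space or is killed by a prime, and so also if $N$ is torsion. In general $N\to N_\Q$ has torsion kernel and cokernel, so $N\otimes_RR'$ has no higher homotopy.

(ii) Take $S$ affine and let $U\to\mc{X}$ be an atlas. By (i), $U\to\mc{Y}$ is faithfully flat and $U\times_{\mc{X}}U\to U\times_{\mc{Y}}U$ is an isomorphism.
\end{proof}

\begin{lemm}\label{lemm:transmute}
Let $\mc{R}$ be a sheaf of rings which is geometric over $S$. For $X=\Spec(A)$, the $S$-stack $R\mapsto\Hom(A,\mc{R}(R))$ is geometric. Closed immersions of affine schemes induce affine morphisms of these stacks.
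\end{lemm}
\begin{proof}
Consider the homomorphisms $A\to B$ which induce affine morphisms. This class is stable under pushout and transfinite composition, and with $A\to B$ it contains $B\otimes_AB\to B$. It contains $\Z[x]\to\Z$ because $\mc{R}$ has affine diagonal. So it contains $\Sym(\Z[n])\to\Z$ for all $n\geq0$, and therefore every map which is surjective on $\pi_0$. For the first claim, choose a surjection onto $A$ from a polynomial ring, whose stack is a power of $\mc{R}$.
\end{proof}

\subsubsection{Complete morphisms}
We call $\mc{X}\to S$ complete if for every $S$-stack $T$ the map
\[\Hom_S(T,\mc{X})\to\prod_p\Hom_S(T_p,\mc{X})\]
is an isomorphism. Both sides take colimits in $T$ to limits. So it is enough to consider affine $T$, and the condition is local on $S$. Complete morphisms are stable under composition, base change and limits. Any morphism between complete $S$-stacks is complete.

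\subsection{Reminders on the $p$-adic theory}

\subsubsection{The stacks}\label{subsubsec:padic}
Let $W^{(p)}$ be the $p$-typical Witt vectors over $\Z$ and put $\D_p=W^{(p)}/p$. As $FV=p$, the Frobenius induces a homomorphism $\Ga\to\D_p$, which sends $x$ to $[x^p]$.

Let $R$ be $p$-nilpotent. Then $\Sigma_p(R)$ consists of the divisors on $W^{(p)}$ which are isomorphic to $p$ at every geometric point. These come from invertible $W^{(p)}(R)$-modules. By \cite[\S6]{GM}, $\Sigma'_p(R)$ consists of triples $(t,\xi,u)$, where $t$ is a divisor on $\Ga$, $\xi\in\Sigma_p(R)$, and $u:\xi_{\D_p}\to t_{\D_p}$ is a morphism between the induced divisors on $\D_p$. The points of $X^{\Ny_p}$ above such a triple are the points of $X$ with values in the ring
\[(W^{(p)}/\xi\times_{\D_p/t}\Ga/t)(R).\]
The loci where $u$, respectively $t$, is invertible give two open immersions $j_{HT},j_{\dR}:X^{\Prism_p}\to X^{\Ny_p}$. Their coequaliser is $X^{\Syn_p}$.

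\subsubsection{Their cohomology}\label{subsubsec:padic-cohomology}
Let $S$ be a semiperfectoid ring, possibly animated. Then $\Spf(S)^{\Ny_p}$ is the formal Rees stack of the Nygaard filtration $\Fil^*\Prism_S$, and $j_{HT}$ and $j_{\dR}$ induce the Frobenius and the canonical map. Quasisyntomic covers induce fpqc epimorphisms on filtered prismatizations. For these facts see \cite[Theorem 6.11.7, \S6.12]{GM}, and \cite[\S5.5]{Bh} in the quasiregular case. The Breuil--Kisin twist $\mc{O}\{1\}$ is a line bundle on $\Sigma''_p$, and on $\Spf(S)^{\Ny_p}$ the bundle $\mc{O}\{1\}\otimes\mc{L}^{-1}$ is pulled back from the $\Prism_S$-module $\Prism_S\{1\}$.

Nygaard-completed prismatic cohomology and syntomic cohomology satisfy $p$-complete flat descent on all rings \cite[\S\S5.5, 5.8, 7.4]{BL1}. It follows that for every $X=\Spec(A)$
\begin{equation}\label{eq:padic}
R\Gamma(\wh{X}_p^{\Ny_p},\mc{O}\{n\}\otimes\mc{L}^{m-n})\simeq\Fil^m\wh{\Prism}_A\{n\},\qquad R\Gamma(X_p^{\Syn_p},\mc{O}\{n\})\simeq\Z_p(n)(A).
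\end{equation}

If $S$ is quasiregular semiperfectoid, then $\THH(S)^\wedge_p$ is even and $\pi_0\TC^-(S)^\wedge_p=\wh{\Prism}_S$ as filtered rings, with $\gr^0=S$ (\cite[\S7]{BMS}, \cite[Theorem 13.1]{BS}). The identifications of $\gr^0$ with $S$ that we use all agree. Indeed, a natural ring endomorphism of $S$ descends to an endomorphism of the ring scheme $\Ga$ over $\Spf(\Z_p)$, and so is the identity.

\section{de Rham cohomology over $\Z$}\label{sec:dr}

\subsection{The de Rham stack}

\subsubsection{}\label{subsubsec:sharp}
Let $\Ga^\sharp=\Spec(\Z\langle a\rangle)$ be the divided power additive group. There is an exact sequence of its representations
\[0\to\Z\to\Z\langle a\rangle\xrightarrow{d/da}\Z\langle a\rangle\to0.\]
Hence, over any ring, the cohomology of a representation $V$ is computed by the complex $V\to V$ given by the infinitesimal action.

Over $\mc{A}$ put $\mc{L}^\sharp=\mc{L}\otimes\Ga^\sharp$ and $\Ga^{\dR}=\Cone(t:\mc{L}^\sharp\to\Ga)$. Define $X^{\dR}$ by $R\mapsto X(\Ga^{\dR}(R))$ for affine $X$, and by gluing in general. Over $\Q$ we have $\Ga^\sharp=\Ga$, and this is the stack of \cite[\S2]{Gu}.

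The following is well known in the smooth case (cf.\ \cite[\S2.5]{Bh}). The reduction to surjections in the proof is in the spirit of \cite{Mao}.

\begin{prop}\label{prop:dr}
For every $X=\Spec(A)$ there is a natural multiplicative isomorphism $\Fil^*\wh{\dR}_A\isomto R\Gamma(X^{\dR},\mc{L}^*)$.
\end{prop}
\begin{proof}
For a homomorphism $B\to A$ put $(A/B)^{\dR}=X^{\dR}\times_{\Spec(B)^{\dR}}(\Spec(B)\times\mc{A})$. Suppose first that $B$ is polynomial over $\Z$ and $A$ is polynomial over $B$, both finitely generated. The \v{C}ech nerve of the cover $X\times\mc{A}\to(A/B)^{\dR}$ is given by the Rees algebras of the divided power envelopes of the diagonals. The filtered Poincar\'e lemma \cite[\S\S6--7]{BO} then gives an isomorphism
\[c_{A/B}:\Fil^*\wh{\dR}_{A/B}\to R\Gamma((A/B)^{\dR},\mc{L}^*).\]
Left Kan extension and completion define $c_{A/B}$ for all $B\to A$. Its associated graded maps $\bigoplus_m\wedge^mL_{A/B}[-m]$ to the graded ring of functions on $\underline{\Hom}(L_{A/B},\Ga^\sharp[1])$, and is the tautological map in weight one.

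For $\Z[x]\to\Z$ both graded rings are divided power algebras on one generator, so $c_{A/B}$ is an isomorphism. The same is clear for the identity of $\Z[x]$. These two maps generate, under colimits, all maps which are surjective on $\pi_0$. For such maps $(A/B)^{\dR}$ is affine over $\mc{A}$ by (\ref{lemm:transmute}), so both graded rings commute with colimits. Thus $c_{A/B}$ is an isomorphism for all surjections.

Now choose a surjection $B\to A$ with $B$ polynomial, and let $B^\bullet$ be the \v{C}ech nerve of $\Z\to B$. Then $(A/B^\bullet)^{\dR}$ is the \v{C}ech nerve of a cover of $X^{\dR}$. It remains to show that $\wedge^mL_A\simeq\lim\wedge^mL_{A/B^\bullet}$. The cosimplicial object has a finite filtration with graded pieces $\wedge^{m-i}L_A\otimes\wedge^i(A\otimes L_{B^\bullet}[1])$. Those with $i>0$ have zero limit, because $A\otimes L_{B^\bullet}=(A\otimes\Omega^1_B)^{\oplus(\bullet+1)}$ is cosimplicially contractible.
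\end{proof}

\section{Witt vectors}\label{sec:witt}

\subsection{Reminders}

\subsubsection{The ring scheme $\wt{W}$}\label{subsubsec:local}
We recall some facts from \cite[\S\S3--4]{Gu}. Let $W$ be the big Witt vectors, $g_n$ the ghost components, $VW=\ker(g_1)$, and $W[F]=\bigcap_p\ker(F_p)$. The map $g_1$ identifies $W[F]$ with $\Ga^\sharp$. The quotient $\wt{W}=W/W[F]$ is a flat affine ring scheme, and $VW$ is an invertible $\wt{W}$-module.

Over $\Z_{(p)}$ we have $W=\prod_{(m,p)=1}W^{(p)}$. The map $W\to\wt{W}$ is then $F$ on the factor $m=1$ and the identity on the others, and the divisor $VW\to\wt{W}$ is isomorphic to $(p,1,1,\ldots)$. The projections onto the first factor are defined over $\Z$. They are the maps
\[\phi_p:\wt{W}\to W^{(p)},\qquad w_p:VW\to W^{(p)}\]
obtained by following $W\to W^{(p)}$ with $F$ and with $V^{-1}$. For $v\in VW$ we have $\phi_p(v)=pw_p(v)$.

\subsubsection{Distinguished elements}
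Let $W_{HT}\subset VW$ be the flat affine scheme of generators of the $\wt{W}$-module $VW$. Over $\Z_{(p)}$, a vector $v$ lies in $W_{HT}$ when $w_p(v)$ and the components with $m>1$ are units. So $W_{HT}$ is the localisation of $VW$ at the functions $g_{p^r}/p$ for $r\geq1$ and $g_n$ for the remaining $n>1$. In particular, membership can be tested at geometric points.

Let $W_{\dist}\subset W$ consist of the vectors $d=[x]+v$ with $x$ nilpotent and $v\in W_{HT}$. Then $\Sigma_\Z=W_{\dist}/W^\times$. For such $d$ we have
\begin{equation}\label{eq:phi}
\phi_p(d)=[x^p]+pw_p(v).
\end{equation}
If $x^N=0$, then $\phi_p(d)$ divides $p^N$, because $w_p(v)$ is a unit.

\subsection{The ring stack $\D$}

\subsubsection{}
Put $\D=\Cone(VW\to\wt{W})$. The map $W\to\wt{W}$ induces a homomorphism $\Ga=W/VW\to\D$, which is a $\Ga^\sharp$-torsor. Since $W\to\Ga$ and $\wt{W}\to\D$ are both $VW$-torsors,
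\begin{equation}\label{eq:W}
W=\wt{W}\times_\D\Ga.
\end{equation}
The pair $(w_p,\phi_p)$ defines a homomorphism of $\Ga$-algebras $\D\to\D_p$.

\begin{prop}\label{prop:product}
Let $d\in W_{\dist}(R)$ and $t\in R$.
\begin{enumerate}
\item The maps $\D\to\prod_p\D_p$ and $\wt{W}/d\to\prod_pW^{(p)}/\phi_p(d)$ are isomorphisms.
\item The stacks $\D$, $\D/t$ and $\wt{W}/d$ are complete over $\Spec(R)$.
\item For $N\geq1$, the map $(w_p)_p:W_{HT}\to\prod_p(W^{(p)}/p^N)^\times$ is affine and faithfully flat.
\end{enumerate}
\end{prop}
\begin{proof}
(i) All four stacks are geometric, so we can use (\ref{lemm:fibral}). The factor indexed by $p$ is a point wherever $p$ is invertible. Over $\Q$ both sides are therefore a point. Over $\F_p$ the claim follows from (\ref{subsubsec:local}), as the components of $d$ with $m>1$ are units.

(ii) The functor $W^{(p)}$ is a limit of iterated extensions of $\Ga$. So it is a sheaf of complexes, and $\lim_kW^{(p)}(R'/\ell^k)=W^{(p)}(R')^\wedge_\ell$ for every prime $\ell$. Both statements pass to the quotients by $p$, by $(p,[t^p])$ and by $\phi_p(d)$. These quotients are $p$-nilpotent rings, so they are $p$-complete and have zero $\ell$-completion for $\ell\neq p$. Thus they define complete stacks. Now take the product over $p$.

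(iii) The map is affine because its target has affine diagonal. Over $\Q$ the target is a point. Over $\F_p$ the map is the projection onto $W^{(p),\times}$ followed by the flat cover $W^{(p),\times}\to(W^{(p)}/p^N)^\times$. Apply (\ref{lemm:fibral}).
\end{proof}

\section{The stack $\Sigma'_\Z$}\label{sec:sigma}

\subsection{Definition and local descriptions}

\subsubsection{Definition}
Consider triples $(t,\xi,u)$ over a ring $R$, where $t:\mc{L}\to\Ga$ and $\xi:P\to\wt{W}$ are divisors and $u:\xi_\D\to t_\D$ is a morphism of divisors on $\D$. Let $\Sigma'_\Z$ be the stack of triples such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $t\in\mc{B}(R)$, and
\item at each point of $\Spec(R)$, the divisor $\xi$ is isomorphic to $VW\to\wt{W}$ over some extension of the residue field.
\end{enumerate}
Over $\Sigma'_\Z$ we define the sheaf of rings
\begin{equation}\label{eq:ring}
\Ga^{\Ny}=\wt{W}/\xi\times_{\D/t}\Ga/t.
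\end{equation}
By (\ref{eq:W}) it receives a homomorphism from $W$. The fibre of this map is $M=P\times_{\mc{L}\otimes\D}\mc{L}$, an extension of $P$ by $\mc{L}^\sharp$. So $M$ is a flat affine group scheme, and $\Ga^\Ny=\Cone(M\to W)$ is geometric over $\Sigma'_\Z$.

\begin{prop}\label{prop:chart}
Let $U\subset\A^2\times W_{HT}$ consist of the points $(u,t,v)$ such that $t$ lies in $\mc{B}$ and $ut$ is nilpotent. Taking $\xi$ to be the image of $d=[ut]+v$ defines an affine faithfully flat map $U\to\Sigma'_\Z$. In particular $\wh{\Sigma}'_\Z\to\mc{A}$ is flat and geometric.
\end{prop}
\begin{proof}
Start with an arbitrary triple. Trivialise $\mc{L}$ and $P$, and lift the resulting element $u\in\D$ to $\Ga$. These choices form torsors under $\Gm$, $\wt{W}^\times$ and $\Ga^\sharp$. What remains is $u,t\in\Ga$, $\xi\in\wt{W}$ and a path from $\xi$ to $ut$ in $\D$. By (\ref{eq:W}), the last two amount to a Witt vector $d=[ut]+v$ with $v\in VW$. So $\A^2\times VW$ is affine and faithfully flat over the stack of all triples.

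It remains to examine (b) over an algebraically closed field, assuming (a). In characteristic zero $t=0$, and (b) says that $v\in W_{HT}$. In characteristic $p$, by (\ref{subsubsec:local}) and (\ref{eq:phi}), it says that $ut=0$ and $v\in W_{HT}$.
\end{proof}

\begin{prop}\label{prop:local}\
\begin{enumerate}
\item We have $(\Sigma'_\Z)_p=\Sigma'_p$, and $\Ga^\Ny$ restricts to the ring stack of \textup{(\ref{subsubsec:padic})}.
\item We have $(\Sigma'_\Z)_\Q=\mc{A}_\Q$, and $\Ga^\Ny$ restricts to $\Ga/t$.
\item The substack of $\Sigma'_\Z$ where $u$ is invertible is $\Sigma_\Z$, and $\Ga^\Ny$ restricts to $W/d$.
\item There is a section $\mc{B}\to\Sigma'_\Z$ along which $\Ga^\Ny$ pulls back to $\Cone(\mc{L}^\sharp\to\Ga)$. The locus $u=0$ in $U$ factors through it.
\end{enumerate}
\end{prop}
\begin{proof}
(i) On $p$-nilpotent rings $\D=\D_p$. Condition (b) says that the first component of $\xi$ lies in $\Sigma_p$ and that the others are isomorphisms.

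(ii) On $\Q$-algebras $\D=0$, and (b) says that $\xi$ is an isomorphism.

(iii) A divisor on $W$ gives a triple with $u$ invertible, and this construction is fully faithful by (\ref{eq:W}). The affine flat map $\Gm\to\D^\times$ is surjective. Indeed, $\D=0$ in characteristic zero, and an element of a field of characteristic $p$ is a unit in $\D$ only if it is non-zero. So if $u$ is invertible we may locally take $u=1$ in (\ref{prop:chart}), and the triple then comes from $d\in W$. Finally, $(1,t,v)\in U$ if and only if $d\in W_{\dist}$.

(iv) Take $\xi=(VW\to\wt{W})$ and $u=0$, with the tautological nullhomotopy of $VW\to\D$. Then $M=VW\oplus\mc{L}^\sharp$, and we divide $M\to W$ by $VW$. A point $(0,t,v)$ is identified with this triple by $v:\wt{W}\isomto VW$.
\end{proof}

\subsection{Completeness}

\begin{theo}\label{theo:complete}
The morphism $\Sigma'_\Z\to\mc{B}$ is complete.
\end{theo}
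\begin{proof}
Fix $t\in\mc{B}(R)$. We may take $\mc{L}$ to be trivial. Let $\mc{S}$ be the fibre of $\Sigma'_\Z$ over $\Spec(R)$. We show that the map from $\mc{S}$ to the sheaf $T\mapsto\prod_p\mc{S}(T_p)$ is a monomorphism and is locally surjective.

The first statement means that the sheaf of isomorphisms between two points $(\xi,u)$ and $(\xi',u')$ is complete. This sheaf is a fibre of the map
\[\underline{\Isom}(\xi,\xi')\to\underline{\Hom}(\xi_\D,t_\D),\qquad\alpha\mapsto u'\circ\alpha.\]
We may assume that both points come from $U$. The sheaves of morphisms between $\xi$ and $\xi'$, and from $\xi_\D$ to $t_\D$, are then path spaces in $\wt{W}/\xi$, $\wt{W}/\xi'$ and $\D/t$. These are complete by (\ref{prop:product}). The sheaf $\underline{\Isom}(\xi,\xi')$ is a finite limit of such sheaves, so the first statement follows.

For the second, let $(\xi_p,u_p)\in\mc{S}(\Spec(R)_p)$ be given for every $p$. We may replace $R$ by a faithfully flat $R$-algebra. We may do so for all $p$ at once, by taking an infinite tensor product.

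First arrange that the line bundle over $R/p$ induced by $\xi_p$ is trivial. By Nakayama's lemma a generator lifts successively to generators over the rings $W^{(p)}(R/p^k)$. So $\xi_p$ is given by an element of $W^{(p)}(R^\wedge_p)$. Since $\D$ is complete, the $u_p$ define an element of $\D(R)$, and we may assume that it lifts to $u\in R$. Put $x=ut$. Then $\xi_p$ and $x$ have the same image in $\D_p(R^\wedge_p)$, so
\[\xi_p=[x^p]+pc_p\quad\text{for some }c_p\in W^{(p)}(R^\wedge_p).\]
As $\xi_p$ lies in $\Sigma_p$, the element $c_p$ is a unit and $x$ vanishes at all points of characteristic $p$. By (a), $x$ also vanishes at all points of characteristic zero. Hence $x^N=0$ for some $N\geq1$, and $\xi_p$ divides $p^N$ for every $p$.

We have $W^{(p)}(R^\wedge_p)/p^N=W^{(p)}(R)/p^N$. By (iii) of (\ref{prop:product}) we may therefore assume that there is $v\in W_{HT}(R)$ with $w_p(v)\equiv c_p\bmod p^N$ for all $p$. Put $d=[x]+v\in W_{\dist}(R)$. By (\ref{eq:phi}),
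\[\phi_p(d)\in\xi_p+p^{N+1}W^{(p)}(R^\wedge_p)\subset\xi_p\cdot(1+pW^{(p)}(R^\wedge_p)).\]
So the divisor $\xi$ on $\wt{W}$ defined by $d$ restricts to $\xi_p$ for every $p$, and it satisfies (b). Since $\underline{\Hom}(\xi_\D,t_\D)$ is complete, the morphisms $u_p$ come from a morphism $\xi_\D\to t_\D$ over $R$.
\end{proof}

\section{Filtered prismatization and syntomification over $\Z$}\label{sec:functor}

\subsection{Definitions and comparisons}

\subsubsection{}
For $X=\Spec(A)$ let $X^{\Ny_\Z}$ be the $\Sigma'_\Z$-stack $R\mapsto\Hom(A,\Ga^\Ny(R))$. It is geometric over $\Sigma'_\Z$ by (\ref{lemm:transmute}).

\begin{lemm}
Over a point of $U(R)$, a vector $w\in W(R)$ is a unit in $\Ga^\Ny(R)$ if and only if $g_1(w)$ is a unit in $R$.
\end{lemm}
\begin{proof}
By (\ref{eq:ring}) and (\ref{prop:product}), $w$ is a unit if and only if its images in $R/t$ and in each $W^{(p)}(R)/\phi_p(d)$ are units. The ideals $(\phi_p(d))$ and $(p)$ have the same radical. The map $W^{(p)}(R)/p\to R/p$ has square-zero kernel on $\pi_0$, and it sends $\phi_p(w)$ to $g_1(w)^p$. So the condition is that $g_1(w)$ is a unit modulo $t$ and modulo each $p$. These loci cover $\Spec(R)$.
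\end{proof}

\subsubsection{}
Thus $\Ga^\Ny$ is a sheaf of local rings whose units form an open substack. It follows that $X\mapsto X^{\Ny_\Z}$ preserves open immersions and open covers, as well as fibre products. We extend it to all schemes by gluing. By (\ref{prop:local}), pulling back along $\mc{A}\to\Sigma'_\Z$ gives a map $X^{\dR}\to\wh{X}^{\Ny_\Z}$.

Let $X^{\Prism_\Z}\subset\wh{X}^{\Ny_\Z}$ be the preimage of $\Sigma_\Z$. Its ring stack is $W/d$, so on discrete rings it is the stack of \cite{Gu}. For affine $X$, both $X^{\Prism_\Z}$ and $\wh{X}^{\Ny_\Z}$ are geometric over $\mc{A}$.

If $t\in\mc{B}(R)$ is invertible, then $R$ is killed by a positive integer. So the locus in $X^{\Ny_\Z}$ where $t$ is invertible is $\coprod_pX_p^{\Prism_p}$. We glue it to the completions of the locus where $u$ is invertible, and define
\[X^{\Syn_\Z}=\mathrm{coeq}\Big(j_{HT},j_{\dR}:\coprod_pX_p^{\Prism_p}\rightrightarrows X^{\Ny_\Z}\Big).\]
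For any $X\to Y$ the squares formed by $j_{HT}$ and by $j_{\dR}$ are cartesian. By descent for colimits, $X^{\Ny_\Z}=X^{\Syn_\Z}\times_{Y^{\Syn_\Z}}Y^{\Ny_\Z}$.

\begin{theo}\label{theo:fibres}
For every scheme $X$, the $p$-adic completion of $X^{\Prism_\Z}\subset X^{\Ny_\Z}\to X^{\Syn_\Z}$ is
\[X_p^{\Prism_p}\xrightarrow{j_{HT}}X_p^{\Ny_p}\to X_p^{\Syn_p}.\]
Over $\Q$ all three stacks are $X_\Q^{\dR}$.
\end{theo}
\begin{proof}
This follows from (\ref{prop:local}), since colimits commute with base change.
\end{proof}

\subsection{The locus $t=0$}

\subsubsection{}
Let $X=\Spec(A)$. Let $\mc{Z}_X$ be the fibre of $X^{\Ny_\Z}$ over the point $0:\Ga\to\Ga$ of $\mc{B}(\Z)$, so that $X^{\Ny_\Z}_{t=0}=\mc{Z}_X/\Gm$. By a linear stack over $X$ we mean a sheaf of connective $\Ga$-modules, with $\Gm$ acting by scalars. Linear functions have weight one. Thus $\Gamma_m(\mc{Z}):=R\Gamma(\mc{Z}/\Gm,\mc{L}^m)$ is the complex of functions of weight $m$ on a linear stack $\mc{Z}$.

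\begin{prop}\label{prop:linear}
We have $\mc{Z}_{\Spec(\Z)}=\D$. The stack $\mc{Z}_X$ is linear over $X$, and $\mc{Z}_X\to\D\times X$ is a linear map with fibre $\underline{\Hom}(L_A,\Ga^\sharp[1])$. If $X$ is smooth over $\Z$, this map is a gerbe banded by $T_X\otimes\Ga^\sharp$.
\end{prop}
\begin{proof}
When $t=0$, a morphism $\xi_\D\to t_\D$ consists of a linear map $u:P\otimes\D\to\D$ and a nullhomotopy of $\xi_\D$. The latter is a lift of $\xi$ to a map $P\to VW$. In the chart this lift is $v$, so (b) says that it is an isomorphism. The maps $w_p$ trivialise $VW\otimes_{\wt{W}}\D$, so the only remaining datum is $u\in\D$.

Now $\wt{W}/\xi=\D$, while $\Ga/t=\Ga\oplus\Ga[1]$ and $\D/t=\D\oplus\D[1]$ are trivial square-zero extensions. The nullhomotopy identifies $\D/\xi_\D$ with $\D\oplus\D[1]$. The map $\wt{W}/\xi\to\D/\xi_\D$ is a section $(1,\partial)$ which does not depend on $u$, and the map to $\D/t$ is $(1,u\partial)$. So the fibre of $\mc{Z}_X(R)$ over $x:A\to R$ is the fibre of the $R$-linear map
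\[\D(R)\oplus\Hom_A(L_A,R[1])\to\Hom_A(L_A,\D(R)[1]),\qquad(u,\delta)\mapsto\delta-u\cdot\partial x.\]
The claims follow because $\Ga\to\D$ is an epimorphism with fibre $\Ga^\sharp$.
\end{proof}

\begin{rema}
The Hodge--Tate locus $\Delta_\Z=(\Sigma_\Z)_{t=0}$ is therefore $\D^\times/\Gm$, and
\[\Delta_\Z(\Z)=\Big(\prod_p(W^{(p)}(\Z)/p)^\times\Big)/\{\pm1\}.\]
This surjects onto $(\prod_p\F_p^\times)/\{\pm1\}$, so it is uncountable. In \cite[\S4.1]{Gu} it was left open whether $\Delta_\Z(\Z)$ has just one object.
\end{rema}

We need the following form of the contraction principle for actions of the monoid $\A^1$.

\begin{lemm}\label{lemm:weights}
Let $\mc{Z}$ be linear over a stack $X$, and let $s:X\times B\Gm\to\mc{Z}/\Gm$ be the zero section. Let $E\in D(\mc{Z}/\Gm)$ be either perfect, or pulled back from a graded abelian group with weights bounded below.
\begin{enumerate}
\item If $s^*E=0$ then $E=0$.
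\item If $s^*E$ has weights $\geq0$ then $R\Gamma(\mc{Z}/\Gm,E)\isomto R\Gamma(X,(s^*E)_0)$.
\end{enumerate}
\end{lemm}
\begin{proof}
The multiplicative monoid $\A^1$ acts on $\mc{Z}$. So $\mc{Z}$ is the colimit of the bar construction $\A^1\times(\A^1)^\bullet\times\mc{Z}$, on which $\Gm$ acts through the first factor. The point $0$ is an equivariant retract of $\A^1$. Hence the colimit of $\{0\}\times(\A^1)^\bullet\times\mc{Z}$ is the retract of $\mc{Z}$ given by multiplication by zero, which is $X$.

This reduces both claims to the inclusion $\{0\}\times\Spec(R)\subset\A^1\times\Spec(R)$. There $E$ is a graded $R[y]$-complex with weights bounded below. Its part of lowest weight agrees with that of $E/y$, which gives both claims.
\end{proof}

\subsection{Direct images}

\begin{theo}\label{theo:basechange}
Let $f:X\to Y$ be quasi-compact and quasi-separated, and of finite type on underlying classical schemes. Then $Rf_*^{\Prism_\Z}$, $Rf_*^{\Ny_\Z}$ and $Rf_*^{\Syn_\Z}$ commute with arbitrary base change.
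\end{theo}
\begin{proof}
The claim is local on the target and stable under base change, so it is enough to treat $f^{\Ny_\Z}$. Using finite open covers, we may assume that $X$ and $Y$ are affine. Embed $X$ in $\A^n_Y$. By (\ref{lemm:transmute}) we are reduced to the geometric stack $(\Ga^\Ny)^n$ over a point of $U(R)$.

It is enough to bound the cohomological dimension of its discrete quasi-coherent sheaves, since $R\Gamma$ then commutes with colimits and hence with base change \cite[\S9.1.5]{Lu}. As $ut$ is nilpotent, every such sheaf has a finite filtration whose graded pieces are killed by $u$ or by $t$. Where $u=0$ the stack is $\Ga^n/(\Ga^\sharp)^n$, by (\ref{prop:local}). Where $t=0$ it is a gerbe over $\Ga^n$ banded by $(\Ga^\sharp)^n$, by (\ref{prop:linear}). In both cases (\ref{subsubsec:sharp}) gives the bound $n$.
\end{proof}

\begin{coro}\label{coro:basechange}
If $X$ is of finite type over $\Z$, then $Li_p^*H_{\Syn_\Z}(X)\simeq H_{\Syn_p}(X_p)$, and $Li_\Q^*H_{\Syn_\Z}(X)$ corresponds to $\Fil^*\wh{\dR}_{X_\Q}$ under the Rees equivalence. The same holds for $\Ny$ and $\Prism$.
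\end{coro}
\begin{proof}
Combine (\ref{theo:basechange}), (\ref{theo:fibres}) and (\ref{prop:dr}).
\end{proof}

\subsection{The universal property}

\subsubsection{}
For affine $X$ let $X^{\inf}$ be the $\mc{B}$-stack $R\mapsto X(R/t)$. A $\mc{B}$-morphism $T\to X^{\inf}$ is the same as a morphism $T_{t=0}\to X$. The projection $\Ga^\Ny\to\Ga/t$ gives a map $X^{\Ny_\Z}\to X^{\inf}$, which is an isomorphism over $\Q$.

\begin{theo}\label{theo:universal}
For affine $X$, the stacks $X^{\Ny_\Z}$ and $X^{\Prism_\Z}$ are complete over $X^{\inf}$. That is, for every stack $T$ over $X^{\inf}$,
\[\Hom_{X^{\inf}}(T,X^{\Ny_\Z})\isomto\prod_p\Hom_{X^{\inf}}(T_p,X_p^{\Ny_p}),\]
and likewise for $\Prism$.
\end{theo}
\begin{proof}
The map $\Ga^\Ny\to\Ga/t$ is a base change of $\wt{W}/\xi\to\D/t$, so it is complete by (\ref{prop:product}). Since $X$ is a limit of affine spaces, $X^{\Ny_\Z}\to X^{\inf}\times_{\mc{B}}\Sigma'_\Z$ is complete. Now apply (\ref{theo:complete}). The inclusion $X^{\Prism_\Z}\subset X^{\Ny_\Z}$ is locally a base change of $\D^\times\subset\D$, which is a map of complete stacks.
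\end{proof}

\begin{coro}
There is an affine faithfully flat map $\Spf(\Z[[t]])\to\Sigma_\Z$ whose $p$-adic completion, for every $p$, is given by the Breuil--Kisin prism $(\Z_p[[z]],(z-p))$ with $z=t+p$.
\end{coro}
\begin{proof}
These prisms give faithfully flat maps $\Spf(\Z_p[[t]])\to\Sigma_p$ over $\mc{A}$ \cite[\S3.2]{BL1}. Apply (\ref{theo:universal}) with $X=\Spec(\Z)$, and then (\ref{lemm:fibral}).
\end{proof}

\begin{theo}\label{theo:unique}
Let $X\mapsto X^?$ be a functor to geometric stacks over $\mc{A}$, defined on a full subcategory of affine schemes which contains the affine spaces. Suppose we are given natural $\mc{A}$-isomorphisms
\[\alpha_p:X^?_p\isomto X_p^{\Prism_p}\quad\text{for all }p,\qquad\alpha_\Q:X^?_\Q\isomto X_\Q^{\dR}.\]
Then there is a unique natural $\mc{A}$-isomorphism $X^?\isomto X^{\Prism_\Z}$ inducing all the $\alpha_p$, and it induces $\alpha_\Q$. The same holds with $\wh{X}^{\Ny}$ in place of $X^{\Prism}$.
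\end{theo}
\begin{proof}
First let $X=\Spec(A)$ be an affine space, and let $\Spec(C^\bullet)$ be the \v{C}ech nerve of an atlas of $X^?_{t=0}$. The rings $C^i$ are flat over $\Z$ by (\ref{lemm:fibral}). The given isomorphisms identify $H^0(C^\bullet_\Q)$ with $A_\Q$ and $H^0((C^\bullet)^\wedge_p)$ with $A^\wedge_p$. For $\Ny$ this is (\ref{lemm:weights}). For $\Prism$ it holds because $X^{\Prism_\Z}_{t=0}\to X\times\D^\times/\Gm\to X$ is a composite of gerbes.

Taking equalisers in the arithmetic squares of the $C^i$ gives
\[H^0(C^\bullet)=A_\Q\times_{(\prod_pA^\wedge_p)_\Q}\prod_pA^\wedge_p,\]
formed along some homomorphism $\theta:A_\Q\to(\prod_pA_p^\wedge)_\Q$ which is natural in $A$. For $A=\Z[x]$, naturality makes each component of $\theta(x)$ an additive power series over $\Q_p$ with value $1$ at $1$. So $\theta(x)=x$, the map $\theta$ is the usual one, and $H^0(C^\bullet)=A$.

Hence, on affine spaces, there is a unique natural map $X^?_{t=0}\to X$ compatible with the $\alpha_p$, and it is also compatible with $\alpha_\Q$. The same then holds for all $X$, because the identity functor of affine schemes is right Kan extended from affine spaces. By (\ref{theo:universal}) we obtain a unique natural map $X^?\to X^{\Prism_\Z}$ inducing the $\alpha_p$. It induces $\alpha_\Q$, so it is an isomorphism by (\ref{lemm:fibral}). The argument for $\wh{X}^{\Ny}$ is identical.
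\end{proof}

\section{Perfect complexes and cohomology}\label{sec:cohomology}

\subsection{Perfect complexes}

The following lemma is a geometric form of the known comparison between the Nygaard and Hodge filtrations (cf.\ \cite[\S5.5]{BL1} and \cite{Mo}).

\begin{lemm}\label{lemm:isogeny}
For $X$ affine and $m\geq0$, the cohomology groups of the fibre of
\[R\Gamma(X^{\Ny_\Z}_{t=0},\mc{L}^m)\to R\Gamma(X^{\dR}_{t=0},\mc{L}^m)\]
are killed by $m!$. For $m<0$ both sides vanish.
\end{lemm}
\begin{proof}
The stack $\mc{Z}'=\mc{Z}_X\times_\D\Ga$ is linear over $X$, and $\mc{Z}_X=\mc{Z}'/\Ga^\sharp$. Let $K=\bigoplus_m\Gamma_m(\mc{Z}')$. This is a graded $\Z[u]$-complex, with weights $\geq0$ by (\ref{lemm:weights}). The target of our map is $(K/u)_m$.

By (\ref{lemm:weights}) again, functions of weight $>m$ on $(\Ga^\sharp)^k$ contribute nothing to $\Gamma_m(\mc{Z}'\times(\Ga^\sharp)^k)$. The remaining functions form a finite free $\Z$-module. Hence
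\[\Gamma_m(\mc{Z}'\times(\Ga^\sharp)^k)=(K\otimes\Z\langle a\rangle^{\otimes k})_m.\]
So $K$ descends to an object $\mc{K}\in D(\D/\Gm)$, and the source of our map is $R\Gamma(\D/\Gm,\mc{K}\otimes\mc{L}^m)$.

Now let $\mc{K}$ be any object of $D(\D/\Gm)$ whose underlying complex $K$ has weights $\geq i$. The \v{C}ech complex shows that $R\Gamma(\mc{K}\otimes\mc{L}^m)$ is zero for $m<i$ and is $K_i$ for $m=i$. This gives a map $K_i\otimes\mc{L}^{-i}\to\mc{K}$ whose cone has weights $>i$. By iterating, we reduce to one object $V\otimes\mc{L}^{-i}$, with $V\in D(\Z)$, for each $0\leq i\leq m$.

For such an object, (\ref{subsubsec:sharp}) identifies the source with the part of weight $m-i$ in $V\otimes(\Z[u]\to\Z[u]\,du)$. This is valid for unbounded $V$, since the normalised \v{C}ech complex is finite in each weight. So the fibre is zero if $i=m$, and is $V/(m-i)[-1]$ if $i<m$.
\end{proof}

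\begin{theo}\label{theo:perf}
Let $X$ be a scheme, and let $\mc{X}$ be $\wh{X}^{\Ny_\Z}$, $X^{\Ny_\Z}$ or $X^{\Syn_\Z}$. Then the pullback functor
\[\Phi:\Perf(\mc{X})\to\Perf(X^{\dR})\times_{\prod_p\Perf(X^{\dR}_p)}\prod_p\Perf(\mc{X}_p)\]
is an equivalence.
\end{theo}
\begin{proof}
Both sides are Zariski sheaves in $X$, so let $X=\Spec(A)$. Write $\Phi_k$ for the analogous functor for the restriction of $X^{\dR}\to X^{\Ny_\Z}$ to the locus $t^k=0$.

\emph{Step 1: $\Phi_1$ is an equivalence.} The fibres in (\ref{lemm:isogeny}) are equal to the products of their $p$-adic completions. So $\Phi_1$ is fully faithful on the thick subcategory $\mc{C}$ generated by the powers of $\mc{L}$.

Let $E$ be an object of the target. All its components have the same restriction to the zero section, up to completion. Call it $s^*E\in\Perf(X\times B\Gm)$. If $s^*E=0$ then $E=0$ by (\ref{lemm:weights}). Otherwise, after twisting, we may assume that its lowest weight is zero, with weight zero part $Q\in\Perf(A)$. Applying (\ref{lemm:weights}) to each component gives
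\[R\Hom(\Phi_1(Q\otimes\mc{O}),E)=R\Hom_A(Q,Q).\]
The identity of $Q$ gives a map $\Phi_1(Q\otimes\mc{O})\to E$ whose cone has fewer weights. By induction $E$ lies in $\Phi_1(\mc{C})$. The same argument in the source shows that $\mc{C}$ is the whole source.

\emph{Step 2: $\Phi_k$ is an equivalence.} Let $\Phi'_k$ be the functor for the derived locus $t^k=t=0$. Direct image from this locus to $t=0$ preserves perfect complexes and commutes with base change. Applying Step 1 to the direct image of $E^\vee\otimes E'$ shows that $\Phi'_k$ is fully faithful. By (\ref{eq:patch}) we have $\Phi_{k+1}=\Phi_k\times_{\Phi'_k}\Phi_1$, so the claim follows by induction. The limit over $k$ gives the theorem for $\wh{X}^{\Ny_\Z}$.

\emph{Step 3.} Let $\mc{X}=X^{\Ny_\Z}$. Apply (\ref{eq:patch}) with $a=t^k$ and $b=k!$, and pass to the limit using (\ref{eq:B}). This gives
\[\Perf(\mc{X})=\Perf(\wh{\mc{X}})\times_{\prod_p\Perf(\wh{\mc{X}}_p)}\prod_p\Perf(\mc{X}_p),\]
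and we substitute the result of Step 2. Finally, $X^{\Syn_\Z}$ is the pushout of $X^{\Ny_\Z}$ along $\coprod_pX_p^{\Ny_p}\to\coprod_pX_p^{\Syn_p}$, and $\Perf$ takes colimits to limits.
\end{proof}

\subsection{Topological cyclic homology}

\subsubsection{The motivic filtrations}\label{subsubsec:motivic}
For each $p$, the map $\TP\to\HP$ induces natural multiplicative maps
\[\gamma\{n\}:\Fil^*\wh{\Prism}_{X_p}\{n\}\to(\Fil^*\wh{\dR}_X)^\wedge_p.\]
Using these, the global prismatic complexes are defined by
\[\Fil^m\wh{\Prism}^{\mathrm{gl}}_X\{n\}=\Fil^m\wh{\dR}_X\times_{\prod_p(\Fil^m\wh{\dR}_X)^\wedge_p}\prod_p\Fil^m\wh{\Prism}_{X_p}\{n\}.\]
By \cite[\S6.4]{BL1}, the $n$th motivic graded pieces of $\TC^-(X)$, $\TP(X)$ and $\THH(X)$ are $\Fil^n$, $\Fil^0$ and $\gr^n$ of $\wh{\Prism}^{\mathrm{gl}}_X\{n\}[2n]$. By \cite[Definition 2.30]{Bo},
\[\gr^n\TC(X)[-2n]=\Fil^n\wh{\dR}_X\times_{\prod_p(\Fil^n\wh{\dR}_X)^\wedge_p}\prod_p\Z_p(n)(X_p),\]
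again formed using $\gamma\{n\}$.

On the other hand, by (\ref{eq:padic}) and (\ref{prop:dr}), restriction along $X^{\dR}\to\wh{X}^{\Ny_\Z}$ gives a map $\gamma'$ with the same source and target as $\gamma\{0\}$.

\begin{lemm}\label{lemm:rigid}
We have $\gamma'=\gamma\{0\}$ on $p$-torsion-free quasiregular semiperfectoid rings $S$.
\end{lemm}
\begin{proof}
Put $\Omega=(\wh{\dR}_S)^\wedge_p$ and $N=(L_S)^\wedge_p[-1]$. The graded pieces of $\Omega$ are the completed divided powers of the $p$-completely flat module $N$. So they are discrete and $p$-torsion-free.

Fix $m\geq2$ and consider the two homomorphisms $\wh{\Prism}_S/\Fil^m\to\Omega/\Fil^m$. Their equaliser $C$ is a $p$-complete subring, and $pc\in C$ implies $c\in C$. It contains the image of $W^{(p)}(S^\flat)$, because the surjection $W^{(p)}(S^\flat)\to S$ lifts uniquely along $p$-complete nilpotent thickenings.

The kernel of this surjection maps onto $\gr^1\Omega=N$. Taking products, we see that the image of $C$ in $\Omega/\Fil^m$ has $i$th graded piece containing $i!\,\gr^i\Omega$. So $C[1/p]\to(\Omega/\Fil^m)[1/p]$ is surjective. But $\gamma'[1/p]$ is bijective modulo $\Fil^m$ by (\ref{lemm:isogeny}). Hence $C$ is the whole source.
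\end{proof}

\subsubsection{The Breuil--Kisin twist}
For $S$ as in (\ref{lemm:rigid}), the map $\gamma\{1\}$ is the map on $\pi_2$ of a morphism of even periodic rings. It therefore gives a natural isomorphism $\wh{\Prism}_S\{1\}\otimes_{\gamma'}\Omega\simeq\Omega$. By descent along a quasisyntomic cover $\Z_p\to S$, this identifies the pullback of $\mc{O}\{1\}$ along $\mc{A}_p\to\Sigma''_p$ with $\mc{L}$.

By (\ref{theo:perf}), the line bundle $\mc{L}$ on $\mc{A}=\Spec(\Z)^{\dR}$, the bundles $\mc{O}\{1\}$ on the $\Sigma''_p$, and these identifications define a line bundle on $\Spec(\Z)^{\Syn_\Z}$. We denote it by $\mc{O}\{1\}$.

\begin{theo}\label{theo:tc}
For every quasi-compact, quasi-separated scheme $X$ and every $n\in\Z$ there are natural isomorphisms
\begin{align*}
\gr^n\TC(X)&\simeq R\Gamma(X^{\Syn_\Z},\mc{O}\{n\})[2n],\\
\gr^n\TC^-(X)&\simeq R\Gamma(\wh{X}^{\Ny_\Z},\mc{O}\{n\})[2n],\\
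\gr^n\TP(X)&\simeq R\Gamma(\wh{X}^{\Ny_\Z},\mc{O}\{n\}\otimes\mc{L}^{-n})[2n],\\
\gr^n\THH(X)&\simeq R\Gamma(X^{\Ny_\Z}_{t=0},\mc{O}\{n\})[2n].
\end{align*}
\end{theo}
\begin{proof}
By Zariski descent we may take $X=\Spec(A)$. Restricting sections of $\mc{O}\{n\}\otimes\mc{L}^{*-n}$ to $X_p^{\dR}$ gives a natural map
\[\Fil^*\wh{\Prism}_{X_p}\{n\}\to(\Fil^*\wh{\dR}_X)^\wedge_p.\]
We claim that it is $\gamma\{n\}$. On the rings of (\ref{lemm:rigid}) both sides are discrete, and the claim follows from that lemma and the definition of $\mc{O}\{1\}$. It follows for polynomial rings by quasisyntomic descent. It then follows for all $A$, because the source is left Kan extended from polynomial rings as a functor to $p$-complete, complete filtered complexes \cite[\S5.5]{BL1}.

Now (\ref{theo:perf}), (\ref{prop:dr}) and (\ref{eq:padic}) identify $R\Gamma(X^{\Syn_\Z},\mc{O}\{n\})$ and $R\Gamma(\wh{X}^{\Ny_\Z},\mc{O}\{n\}\otimes\mc{L}^{m-n})$ with the two fibre products in (\ref{subsubsec:motivic}), compatibly in $m$.
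\end{proof}

\section{The even stack of $\TC^-$}\label{sec:even}

\subsection{Reminders}

\subsubsection{Even rings}
Let $B$ be an $\mathbf{E}_\infty$-ring with an action of the circle $\T$. Assume that $B$ is even, meaning that its odd homotopy groups vanish. Then $\pi_{2*}B^{h\T}\to\pi_{2*}B$ is surjective, and its kernel is generated by a non-zero-divisor $t$ of degree $-2$. Put
\[\mc{E}(B)=\Spf(\pi_{2*}B^{h\T})/\Gm,\]
the completion being along $t$. The ideal $(t)$ defines an affine morphism $\mc{E}(B)\to\mc{A}$, and $\mc{E}(B)_{t=0}=\Spec(\pi_{2*}B)/\Gm$.

Let $B\to B'$ be an equivariant map of even rings which is faithfully flat on homotopy groups. Then $\mc{E}(B')\to\mc{E}(B)$ is faithfully flat, and $\mc{E}$ preserves its \v{C}ech nerve. Both statements can be checked modulo $t$.

\subsubsection{Even descent}\label{subsubsec:eff}
Following \cite{HRW}, call $H\to B$ evenly faithfully flat if, for every even $H$-algebra $C$, the ring $B\otimes_HC$ is even and faithfully flat over $C$ on homotopy groups. If such a map is equivariant and $B$ is even, the even stack of $H$ is $\colim\mc{E}(B^\bullet)$, where $B^\bullet$ is the \v{C}ech nerve. It does not depend on $B$, since for a second choice $C$ both colimits agree with $\colim\mc{E}(B^\bullet\otimes_HC^\bullet)$. Compare \cite{Gr1}.

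From now on $A$ is a discrete ring with bounded $p$-power torsion for every $p$, and $L_A$ has Tor-amplitude in $[-1,0]$. Let $x$ be a family of variables indexed by the elements of $A$. We use two facts from \cite[\S4]{HRW}. First, $\THH(Q)\to Q$ is evenly faithfully flat for $Q=\Sph[x]$ and for $Q=\MU[x]$. Second, $B=\THH(A/\MU[x])$ is even.

So $H=\THH(A)\to B$ is a functorial cover of the above kind. We call $\mc{E}_A=\colim\mc{E}(B^\bullet)$ the even stack of $\TC^-(A)$. It is geometric over $\mc{A}$.

\subsection{The comparison}

\begin{theo}\label{theo:even}
For $A$ as above and $X=\Spec(A)$, there is a natural isomorphism $\mc{E}_A\isomto\wh{X}^{\Ny_\Z}$ over $\mc{A}$.
\end{theo}
\begin{proof}
For every even equivariant $H$-algebra $C$, the map $A\to\pi_0C$ defines a map $\mc{E}(C)\to X^{\inf}$. So $\mc{E}_A$ lies over $X^{\inf}$. We will construct natural isomorphisms $(\mc{E}_A)_p\simeq\wh{X}_p^{\Ny_p}$ over $X^{\inf}$, and show that $\mc{E}_A\to X^{\inf}$ is an isomorphism over $\Q$. Then (\ref{theo:universal}) gives a map $\mc{E}_A\to\wh{X}^{\Ny_\Z}$, and it is an isomorphism by (\ref{lemm:fibral}). The two local statements are versions of results of \cite{Gr1}; we prove them in the form we need.

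\emph{At $p$.} Let $S=A\otimes_{\Z[x]}\Z[x^{1/p^\infty}]$, with \v{C}ech nerve $S^\bullet$ over $A$. After $p$-completion this is a quasisyntomic cover whose \v{C}ech nerve consists of quasiregular semiperfectoid rings. The $H$-algebra
\[C=\THH(S/\Sph[x^{1/p^\infty}])=\THH(A/\Sph[x])\otimes_{\Sph[x]}\Sph[x^{1/p^\infty}]\]
is evenly faithfully flat. The $p$-completion $\wh{C}^\bullet$ of its \v{C}ech nerve is $\THH(S^\bullet)^\wedge_p$ \cite[Proposition 11.7]{BMS}, which is even. Flat descent gives the outer isomorphisms in
\[\mc{E}_A\xleftarrow{\ \sim\ }\colim\mc{E}(B^\bullet\otimes_HC^\bullet)\longleftarrow\colim\mc{E}(B^\bullet\otimes_H\wh{C}^\bullet)\isomto\colim\mc{E}(\wh{C}^\bullet).\]

The middle map comes from $p$-adic equivalences of even rings. Such an equivalence is bijective on the kernel and cokernel of $p$ on homotopy groups, since these are the odd and even homotopy groups modulo $p$. So the middle map is termwise an isomorphism modulo $(p,t)$, and hence an isomorphism after $p$-completion. Finally, by (\ref{subsubsec:padic-cohomology}), $\mc{E}(\wh{C}^\bullet)_p$ is the completed filtered prismatization of $\Spec(S^\bullet)_p$, compatibly with the maps to $X^{\inf}$. Its colimit is $\wh{X}_p^{\Ny_p}$.

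\emph{Over $\Q$.} We have $\mc{E}(B^\bullet)_\Q=\mc{E}(B^\bullet_\Q)$, as one checks modulo $t$. So $(\mc{E}_A)_\Q$ is the even stack of $\HH(A_\Q/\Q)$. We compute it with the cover $\HH(A_\Q/P^\bullet)$, where $P^k=\Q[x]^{\otimes(k+1)}$. The maps $P^k\to\pi_0\HH(A_\Q/P^k)^{h\T}$ give a simplicial map
\[\mc{E}(\HH(A_\Q/P^\bullet))\to(A_\Q/P^\bullet)^{\dR}\]
over $X^{\inf}_\Q=X^{\dR}_\Q$. The target has colimit $X^{\dR}_\Q$, as in (\ref{prop:dr}).

In each degree both sides are affine over $\mc{A}$. Let $J=\ker(P^k\to A_\Q)$. Modulo $t$, the map is given by the homomorphism
\[\Sym_{A_\Q}(J/J^2)\to\pi_{2*}\HH(A_\Q/P^k)\]
which sends $f\in J$ to the class of $f/t$. This class is the double suspension $\sigma^2f$ \cite[Lemma A.4.1]{HW}. So the homomorphism is the Hochschild--Kostant--Rosenberg isomorphism, which completes the proof.
\end{proof}

\end{document}
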